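\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theoremm}{Theorem}
\renewcommand{\thetheoremm}{\Alph{theoremm}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Euv}{\mathbf{E}_{u,v}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\cell}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Brownian multiplicative chaos is absolutely continuous\\ with respect to Gaussian multiplicative chaos}
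\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We couple a planar Brownian motion with a Gaussian free field so that the multiplicative chaos built from the Brownian local times is absolutely continuous with respect to the Gaussian multiplicative chaos of the field. One coupling serves for every subcritical parameter and for the critical one. In particular, the two measures have the same local structure. We also show that at typical thick points the square root of the local time equals a Gaussian field, up to an explicit deterministic term and a convergent remainder.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

A log-correlated field is too rough to be exponentiated pointwise, but a regularised and renormalised exponential can converge to a random measure. For Gaussian fields the limit is Kahane's Gaussian multiplicative chaos (GMC) \cite{Kah85}. Jego \cite{Jeg20} carried out this construction for a field which is far from Gaussian, the square root of the local times of planar Brownian motion. The resulting measure is known as Brownian multiplicative chaos.

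It has the same subcritical range, the same carrying dimension and the same conformal covariance as the GMC of the Gaussian free field (GFF). On the other hand, its support has zero area and its normalisation contains an extra logarithmic factor. One may therefore ask whether the two measures are anything more than analogous. We show that they are: Brownian multiplicative chaos is a GMC multiplied by a density.

\medskip

Let $D\subset\R^2$ be a bounded simply connected domain. Let $B$ be a Brownian motion started at $x_0\in D$, with exit time $\tau$, and let $L_{x,\eps}(\tau)$ be the local time of $|B-x|$ at level $\eps$ and time $\tau$. Write $G_D$ for the Green function, normalised so that $G_D(x,y)\sim-\log|x-y|$ near the diagonal. Let $h$ be a GFF with covariance $G_D$ and circle averages $h_\eps$. For $\gamma\in(0,2)$, the Brownian and Gaussian multiplicative chaos measures are
\begin{equation}\label{eq:def}
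\mu^\gamma=\lim_{\eps\to0}\sqrt{|\log\eps|}\,\eps^{\gamma^2/2}e^{\gamma\sqrt{L_{x,\eps}(\tau)/\eps}}\,dx,
\qquad
M^\gamma=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma h_\eps(x)}\,dx,
\end{equation}
see \cite{Jeg20} and \cite{DS11,Ber17}. The critical measures are
\begin{equation}\label{eq:defcrit}
\mu^2=\lim_{\gamma\uparrow2}\frac{\mu^\gamma}{2-\gamma},
\qquad
M^2=\lim_{\gamma\uparrow2}\frac{M^\gamma}{2-\gamma},
\end{equation}
see \cite{Jeg21} and \cite{APS19}. All four limits hold in probability for the vague topology and are nonzero. The last two are constant multiples of the measures obtained with the derivative normalisation, and $\mu^2$ has no atoms \cite{Jeg21}.

\begin{theorem}\label{th:main}
There is a coupling of $B$ and $h$ such that, for every $\gamma\in(0,2]$, almost surely $\mu^\gamma$ is absolutely continuous with respect to $M^\gamma$.
\end{theorem}

Thus $\mu^\gamma$ is equivalent to the restriction of $M^\gamma$ to a Borel subset of the Brownian trace. A restriction is unavoidable, because $M^\gamma$ has full support. The Lebesgue--Besicovitch differentiation theorem turns Theorem \ref{th:main} into a statement about small scales.

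\begin{corollary}\label{cor:local}
Let $\gamma\in(0,2]$. In this coupling, almost surely, the following hold for $\mu^\gamma$-almost every $x$ as $r\to0$.

(i) The ratio $\mu^\gamma(D(x,r))/M^\gamma(D(x,r))$ has a limit in $(0,\infty)$.

(ii) The total variation distance between $\mu^\gamma(\,\cdot\mid D(x,r))$ and $M^\gamma(\,\cdot\mid D(x,r))$ tends to zero.
\end{corollary}

More generally, any almost sure property of $M^\gamma$ which is inherited by absolutely continuous measures also holds for $\mu^\gamma$. Examples are the fine behaviour of the mass of small discs around typical points, the gauge functions of carrying sets, and the absolute continuity of projections (studied for GMC in \cite{FJ19}).

Our second result compares the two fields. Observe $B$ at the times of a Poisson process of rate $4^k/2$, and let $L_k(x)$ be $\pi$ times the conditional expectation of the occupation density at $x$. The precise definition is \eqref{eq:xi}. The quantity $2L_k(x)$ plays the role of $L_{x,\eps}(\tau)/\eps$ for $\eps=2^{-k}$.

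\begin{theorem}\label{th:fields}
In the coupling of Theorem \ref{th:main} we have $h=F+\sum_{k\ge0}X_k$. Here $F$ is continuous on $D$, and the fields $X_k(2^{-k}\,\cdot)$ are i.i.d.\ continuous stationary centred Gaussian fields of variance $\log2$. For every $\gamma\in(0,2)$, almost surely, for $\mu^\gamma$-almost every $x$, the sequence
\[
\sqrt{2L_k(x)}-\sum_{j<k}X_j(x)+\frac1{2\gamma}\log k
\]
converges to a finite limit.
\end{theorem}

The term $\frac1{2\gamma}\log k$ corresponds to the factor $\sqrt{|\log\eps|}$ in \eqref{eq:def}.

\begin{remark}
The coupling does not depend on $\gamma$, but the exceptional null set may. The construction uses extra randomness, and we do not claim that it is canonical.
\end{remark}

\subsection{Relation with other works}

Bass, Burdzy and Khoshnevisan \cite{BBK94} constructed $\mu^\gamma$ for $\gamma<1$. The full subcritical range was reached in \cite{Jeg20} and, by another method, by A\"id\'ekon, Hu and Shi \cite{AHS20}. The measure describes the thick points studied in \cite{DPRZ01}, and it is the scaling limit of the thick points of simple random walk \cite{Jeg23}. In \cite{Jeg20} and \cite{Jeg21} the proofs are modelled on those for GMC, but the Brownian and Gaussian measures are not compared on one probability space.

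An exact relation is known for a different object. A\"id\'ekon, Berestycki, Jego and Lupu \cite{ABJL23} identified the chaos of the Brownian loop soup at critical intensity with the hyperbolic cosine of a GFF. This rests on Le Jan's isomorphism and needs the whole soup: a typical thick point of the soup is visited by infinitely many loops, so the chaos of one loop is singular with respect to it.

The closest precedents for Theorem \ref{th:main} concern fields which are sums of independent terms. Saksman and Webb \cite{SW20} showed that the chaos of a randomised Riemann zeta function is a GMC times a continuous function. Kim and Kriechbaum \cite{KK24} coupled the chaos of a non-Gaussian random Fourier series with a GMC so that the two are equivalent. Basu Roy Chowdhury and Ganguly \cite{CG25} treated that model throughout the subcritical regime. In our setting there is no such sum. The number of independent contributions at a given place and scale is itself the local time, which vanishes almost everywhere. We also treat the critical point.

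Several ideas below come from earlier work. The martingale \eqref{eq:m} is a version of the one in \cite{AHS20}, with Poisson times in place of spatial partitions. The use of Hellinger distances is Kakutani's \cite{Kak48}, in the conditional form of Kabanov, Liptser and Shiryaev (see \cite[Chapter VII]{Shi96}). Gaussian approximation by martingale embedding follows Eldan, Mikulincer and Zhai \cite{EMZ20}. Embeddings are also used in \cite{CG25}, together with perturbation bounds for square roots of covariance matrices. What we need, and prove in Lemma \ref{lem:clt}, is a bound on the error in each fixed direction which does not involve the dimension.

Apart from \eqref{eq:def}, \eqref{eq:defcrit} and the absence of atoms, we use one result on Brownian chaos. Let $p_t$ be the heat kernel, let $\P^t_{y,z}$ be the law of the Brownian bridge of duration $t$, and set
\[
\nu_{y,z}=\pi\int_0^\infty p_t(y,z)\,\P^t_{y,z}\,dt .
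\]
Let $\nu^D_{y,z}$ be its restriction to paths staying in $D$, which has mass $G_D(y,z)$. Let $\Q^{x_0,a}_{x,D}$ be the law of the concatenation of three independent parts: a path with law $\nu^D_{x_0,x}/G_D(x_0,x)$, the excursions of a Poisson point process of intensity $\mathrm{Leb}_{[0,a]}\otimes\nu^D_{x,x}$, and a Brownian motion from $x$ stopped on $\partial D$. Write $R(x,D)$ for the conformal radius.

\begin{theoremm}[Proposition 6.2 of \cite{Jeg20}]\label{th:rooted}
Let $\gamma\in(0,2)$ and $a=\gamma^2/2$. For every measurable $f\ge0$,
\[
\E\int f(x,B)\,\mu^\gamma(dx)=\sqrt{2\pi}\,\gamma\int_D\Q^{x_0,a}_{x,D}[f(x,B)]\,R(x,D)^aG_D(x_0,x)\,dx .
\]
\end{theoremm}

\subsection{Organisation of the paper}

We discover $B$ through its positions at Poisson times of rate $4^k/2$, for $k=0,1,\dots$. Section \ref{sec:prelim} introduces this filtration and two martingales, $m_k(x)$ for the Brownian chaos and $m'_k(x)$ for the Gaussian one. We want to show that $m_k(x)/m'_k(x)$ stays bounded when $x$ is a typical thick point. By Kakutani's principle it is enough that the squared Hellinger distances between $m_{k+1}/m_k$ and $m'_{k+1}/m'_k$ be summable.

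At level $k$, about $k^2$ pieces of the path pass near a thick point. The increment $L_{k+1}-L_k$ is the sum of their independent contributions. In Section \ref{sec:coupling} we couple this sum, square by square, with a Gaussian field $X_k$. Summability requires a relative error smaller than $k^{-1/2}$. The contributions have logarithmic singularities, and a central limit theorem whose squared error is linear in the dimension falls just short of this. With our dimension-free bound the relative error is close to $k^{-1}$.

Section \ref{sec:lln} shows that the pieces near a thick point are well distributed, and Section \ref{sec:hellinger} deduces the Hellinger estimate. Section \ref{sec:proofs} proves the theorems. The critical case uses the fact that this estimate is uniform in $\gamma$ and much stronger than mere summability. Appendix \ref{app:gauss} proves the Gaussian coupling lemmas, and Appendix \ref{app:piece} proves the estimates for a single piece.

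\medskip
\textbf{Notations:} We always write $a=\gamma^2/2$, and $D(x,r)$ is the open disc with centre $x$ and radius $r$. We set $|u|_k=2^k|u|$. When the level $k$ is fixed, $\|f\|_{H^s}$ denotes the Sobolev norm of $f(2^{-k}\,\cdot)$. The letters $c,C$ denote positive constants whose values may change. We fix once and for all
\[
\alpha=10^{-5}.
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{Skeletons}

For $k\ge0$ let $\lambda_k=4^k/2$, $\kappa_k=\lambda_k/\pi$, $\kappa'_k=\kappa_{k+1}-\kappa_k$ and
\[
G_k(u,v)=\pi\int_0^\infty e^{-\lambda_kt}p_t(u,v)\,dt=K_0(|u-v|_k),
\]
where $K_0$ is the modified Bessel function. Then $\kappa_kG_k(u,\cdot)$ is a probability density. Near the diagonal, $G_k(u,v)=\log(r_k/|u-v|)+o(1)$ with $r_k=2^{-k}r_0$ for an absolute constant $r_0$. The resolvent identity reads
\begin{equation}\label{eq:resolvent}
G_k=\sum_{n\ge0}(\kappa'_k)^n\,G_{k+1}^{*(n+1)} .
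\end{equation}

Take a unit Poisson point process on $(0,\infty)^2$, independent of $B$. A time $t$ is a \emph{$k$-mark} if the process has a point $(t,y)$ with $y\le\lambda_k$. We let $B$ run beyond $\tau$, until the first $0$-mark $T$ such that $B_T\notin D$. The \emph{skeleton} $\Sc_k$ is the sequence of positions of $B$ at time $0$ and at the $k$-marks in $(0,T]$. Each mark is labelled by the first level at which it appears. The times are not recorded, but the whole sequence $(\Sc_k)_{k\ge0}$ almost surely determines $(B_t)_{t\le T}$.

A \emph{piece} is a pair $(u,v)$ of consecutive points of $\Sc_k$, and we write
\[
N_k(f)=\sum_{\text{pieces of }\Sc_k}f(u,v).
\]
The skeleton $\Sc_k$ is a stopped random walk with step density $\kappa_kG_k$ and i.i.d.\ labels. Given $\Sc_k$, we obtain $\Sc_{k+1}$ by refining the pieces independently. The points $w_1,\dots,w_n$ inserted into $(u,v)$ have density
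\begin{equation}\label{eq:refine}
(\kappa'_k)^n\,G_{k+1}(u,w_1)G_{k+1}(w_1,w_2)\cdots G_{k+1}(w_n,v)\big/G_k(u,v),\qquad n\ge0 .
\end{equation}
We write $\Euv$ for expectation under this law. Define
\begin{equation}\label{eq:xi}
\xi(y)=\xi_k(u,v;y)=\frac{G_k(u,y)G_k(y,v)}{G_k(u,v)},\qquad L_k(y)=N_k(\xi(y)).
\end{equation}
For a refined piece, let $\Xi(y)$ be the sum of $\xi_{k+1}(\cdot,\cdot\,;y)$ over its sub-pieces, and let
\[
Y(y)=\Xi(y)-\xi(y).
\]
Then $L_{k+1}-L_k$ is the sum of the functions $Y$ over all pieces. By \eqref{eq:resolvent}, $\Euv[Y(y)]=0$.

The following estimates are proved in Appendix \ref{app:piece}.

\begin{lemma}\label{lem:piece}
Fix $x\in\R^2$. Let $g(u)=1+\log_+(1/|u-x|_k)$ and $\bar g=g(u)+g(v)$.

(i) We have $\xi(x)\le C\bar g\,e^{|u-v|_k-|u-x|_k-|v-x|_k}\le C\bar g$.

(ii) For all $n\ge1$, we have $\Euv[\Xi(x)^n]\le n!\,C^n\bar g^{\,n-1}\xi(x)$.

(iii) For $s\in(0,1)$ and $q\ge1$,
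\[
\|\xi\|_{H^s}\le C_s(1+|u-v|_k)^2,\qquad \Euv\big[\|Y\|_{H^s}^q\big]^{1/q}\le C_{s,q}(1+|u-v|_k)^3 .
\]
\end{lemma}

\subsection{The Gaussian field}\label{subsec:field}

The reference measure for pieces is
\[
\Pi_k(du,dv)=\kappa_k^2\,G_k(u,v)\,du\,dv .
\]
It satisfies $\Pi_k(\xi(y))=1$, and should be thought of as the intensity of pieces in a region where $L_k\equiv1$. By \eqref{eq:resolvent} and \eqref{eq:refine}, the sub-pieces $(w,w')$ of $(u,v)$ have intensity
\[
\big[\delta_u+\kappa'_kG_k(u,\cdot)\big](dw)\,\frac{G_{k+1}(w,w')}{G_k(u,v)}\,\big[\delta_v+\kappa'_kG_k(\cdot,v)\big](dw').
\]
Integrating against $\Pi_k$ gives $\Pi_{k+1}$. In other words, refinement maps $\Pi_k$ to $\Pi_{k+1}$.

Let $\Upsilon_k(y,z)=\Pi_k(\xi(y)\xi(z))$. By scaling, $\Upsilon_k(y,z)=\Upsilon_0(2^ky,2^kz)$. By Lemma \ref{lem:piece}, $\Upsilon_0$ is bounded and continuous, and tends to zero as $|y-z|\to\infty$.

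Let $\mathcal W_k$ be a white noise on the space of refined pieces, whose intensity is $\Pi_k$ followed by \eqref{eq:refine}. The fields of Theorem \ref{th:fields} will have the law of
\begin{equation}\label{eq:X}
X_k(y)=\frac1{\sqrt2}\int Y(y)\,d\mathcal W_k .
\end{equation}
To find the covariance, expand $\Xi(y)\Xi(z)$ as a sum over pairs of sub-pieces. The diagonal terms integrate to $\Upsilon_{k+1}(y,z)$. By \eqref{eq:resolvent}, the terms in which the sub-piece carrying $y$ comes strictly first have $\Euv$-expectation $G_k(u,y)(G_k-G_{k+1})(y,z)G_k(z,v)/G_k(u,v)$. Hence
\begin{equation}\label{eq:cov}
\E[X_k(y)X_k(z)]=\big(G_k-G_{k+1}-\tfrac12\Upsilon_k+\tfrac12\Upsilon_{k+1}\big)(y,z).
\end{equation}
In particular the variance is $\log2$. Translation invariance and Lemma \ref{lem:piece}(iii) with $s=1/2$ give
\begin{equation}\label{eq:holder}
\E[(X_k(y)-X_k(z))^2]\le C|y-z|_k ,
\end{equation}
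so $X_k$ has a continuous version. The same argument applies to a Gaussian field with covariance $\Upsilon_0$.

Suppose that the $X_k$ are independent, and write $X_{<k}=\sum_{j<k}X_j$. By \eqref{eq:cov}, the field $X=\sum_kX_k$ has covariance $G_0-\frac12\Upsilon_0$, which is $-\log|y-z|$ plus a continuous function. For $\gamma<2$, let $M_X^\gamma$ be its GMC, normalised so that its mean is Lebesgue measure. Its convolution approximations converge in $L^1$ \cite{Sha16,Ber17}, and therefore
\begin{equation}\label{eq:mprime}
\E[M_X^\gamma(dx)\mid X_0,\dots,X_{k-1}]=m'_k(x)\,dx,\qquad m'_k(x):=e^{\gamma X_{<k}(x)-ak\log2}.
\end{equation}

\begin{lemma}\label{lem:gff}
On an enlarged probability space there is a GFF $h$ in $D$ such that $F=h-X$ is continuous on $D$. There is a constant $c_1$ such that $M^\gamma=e^{\gamma F+ac_1}M_X^\gamma$ for all $\gamma<2$.
\end{lemma}

\begin{proof}
Add to $X$ an independent continuous field with covariance $\frac12\Upsilon_0$. This gives the massive free field, with covariance $G_0$. By its domain Markov property, it is the sum on $D$ of a smooth function and of a field whose covariance is the massive Dirichlet Green function $G_{D,0}$. The kernel $G_D-G_{D,0}=\kappa_0\,G_D*G_{D,0}$ is positive definite and locally Lipschitz. Adding an independent continuous field with this covariance gives $h$. The last claim holds because the circle averages of $X$ have variance $|\log\eps|+c_1+o(1)$.
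\end{proof}

\subsection{The rooted measure and its density}\label{subsec:rooted}

Equip paths sampled from $\nu_{y,z}$ with independent marks. Let $\nu^*_{y,z}$ be the restriction to paths with no $0$-mark outside $D$, and let $G_*(y,z)$ be its mass. This is the Green function of Brownian motion killed at rate $\lambda_0$ outside $D$. It satisfies $G_*(y,z)\le C+\log_+(1/|y-z|)$, and $G_*(y,z)+\log|y-z|$ is continuous on $D\times D$. Let $\log R_*(x)$ be the value of the latter function at $(x,x)$.

Let $x\in D\setminus\{x_0\}$ and $\gamma\in(0,2]$. Concatenate the following independent marked paths, which we call \emph{arcs}:
\begin{itemize}
\item[--] an initial arc with law $\nu^*_{x_0,x}/G_*(x_0,x)$;
\item[--] the excursions of a Poisson point process of intensity $\mathrm{Leb}_{[0,a]}\otimes\nu^*_{x,x}$;
\item[--] a final arc, which is a Brownian motion from $x$ stopped at its first $0$-mark outside $D$.
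\end{itemize}
Let $\Q_x$ be the law of the result, multiplied by $R_*(x)^aG_*(x_0,x)$. Let $e_n$ be the $n$-th elementary symmetric polynomial in the values $\xi(x)$ of the pieces of $\Sc_k$, and set
\begin{equation}\label{eq:m}
m_k(x)=r_k^a\sum_{n\ge1}\frac{a^{n-1}}{(n-1)!}\,e_n .
\end{equation}

\begin{lemma}\label{lem:density}
On $\sigma(\Sc_k)$, the measure $\Q_x$ has density $m_k(x)$ with respect to $\P$. Moreover, if $\gamma<2$ and $f\ge0$ is a function of $x$ and of the marked path, then
\begin{equation}\label{eq:dom}
\E\int f\,d\mu^\gamma\le\sqrt{2\pi}\,\gamma\int_D\Q_x[f]\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The excursions which carry a $k$-mark have $\nu^*_{x,x}$-mass $\lim_{y\to x}(G_*-G_k)(x,y)=\log(R_*(x)/r_k)$. So the probability that exactly $n-1$ of them occur, with prescribed skeletons, is $(r_k/R_*(x))^a\,a^{n-1}/(n-1)!$ times the product of the $\nu^*_{x,x}$-densities of these skeletons. For any arc, the density of the skeleton has one factor $\kappa_k$ and one label probability per mark, and one factor $G_k$ per step.

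After concatenation we recover the $\P$-density of $\Sc_k$, except that $n$ of the factors $G_k(u,v)$ are replaced by $G_k(u,x)G_k(x,v)$. Summing over $n$ and over the choice of these $n$ pieces gives \eqref{eq:m}.

The excursions which leave $D$ have $\nu^*_{x,x}$-mass $\log(R_*(x)/R(x,D))$. Restrict $\Q_x$ to the event that the initial arc and all excursions stay in $D$. This restriction is $R(x,D)^aG_D(x_0,x)\,\Q^{x_0,a}_{x,D}$, with the path continued after $\tau$ and marked exactly as under $\P$. So \eqref{eq:dom} follows from Theorem \ref{th:rooted}.
\end{proof}

Write $L=L_k(x)$ and $L^{(j)}=L_k^{(j)}(x)=N_k(\xi(x)^j)$.

\begin{lemma}\label{lem:asymp}
We always have $m_k(x)\le Cr_k^aL^{1/4}e^{\gamma\sqrt{2L}}$. If $L^{(3)}\le KL$ and $L$ is large in terms of $K$, then
\[
\log m_k(x)=a\log r_k+\gamma\sqrt{2L}+\frac14\log L-\frac{aL^{(2)}}{2L}+c_\gamma+O_K(L^{-1/2})
\]
for a real constant $c_\gamma$. Both estimates are uniform for $\gamma$ in compact subsets of $(0,2]$.
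\end{lemma}

\begin{proof}
Since $e_n\le L^n/n!$, the sum in \eqref{eq:m} is at most $\sqrt{L/a}\,I_1(2\sqrt{aL})$, where $I_1$ is the modified Bessel function. This gives the first claim, as $2\sqrt{aL}=\gamma\sqrt{2L}$.

The sum also equals $\frac1{2\pi i}\oint e^{az}\prod(1+\xi(x)/z)\,dz$, where the product is over the pieces. Take $z=\sqrt{L/a}\,e^{i\phi}$. Each $\xi(x)$ is at most $(KL)^{1/3}\le|z|/2$, and $L^{(2)}\le\sqrt K L$. Expanding the logarithm of the product, the sum becomes
\[
\frac{\sqrt{L/a}}{2\pi}\int_{-\pi}^\pi e^{2\sqrt{aL}\cos\phi}\,
\mathrm{Re}\exp\Big(i\phi-\frac{aL^{(2)}}{2L}e^{-2i\phi}+O_K(L^{-1/2})\Big)d\phi .
\]
The real part equals $e^{-aL^{(2)}/2L}\big(1+O_K(\phi^2+L^{-1/2})\big)$. Laplace's method concludes.
\end{proof}

\section{Construction of the coupling}\label{sec:coupling}

We use two lemmas, proved in Appendix \ref{app:gauss}. In both, $\Hc$ is a separable Hilbert space and $C$ is an absolute constant.

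\begin{lemma}\label{lem:gauss}
Let $\Sigma$ be a covariance operator on $\Hc$ and let $b>0$. To each covariance operator $\Gamma$ one can associate a jointly Gaussian coupling $(U,V)$ of $\Nc(0,\Gamma)$ and $\Nc(0,\Sigma)$, with expectation $\E_\Gamma$, so that the following holds. If $\mathbf m$ is any measure of mass at most one satisfying
\begin{equation}\label{eq:hyp}
\int\|(\Gamma-\Sigma)\vartheta\|^2\,\mathbf m(d\Gamma)\le b\,\langle\vartheta,\Sigma\vartheta\rangle\qquad\text{for all }\vartheta\in\Hc,
\end{equation}
then
\[
\int\E_\Gamma\big[\langle U-V,\theta\rangle^2\big]\,\mathbf m(d\Gamma)\le Cb\log\Big(2+\frac{\|\Sigma\|}b\Big)\|\theta\|^2\qquad\text{for all }\theta\in\Hc .
\]
\end{lemma}

\begin{lemma}\label{lem:clt}
Let $S$ be a sum of $n$ independent centred random vectors in $\Hc$, each of norm at most $\beta$. Then $S$ can be coupled with a centred Gaussian vector $U$ having the same covariance, so that
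\[
\E\big[\langle S-U,\theta\rangle^2\big]\le C\beta^2\log^2(2n)\,\|\theta\|^2\qquad\text{for all }\theta\in\Hc .
\]
\end{lemma}

Take $X_0$ and $X_1$ independent of everything else. Now fix $k\ge2$, and set
\[
\Hc=H^{1+\alpha},\qquad\beta=k^{90\alpha},\qquad b=k^{-2+4\alpha}\beta^2 .
\]
Evaluation at a point is a linear functional on $\Hc$ whose norm does not depend on $k$.

The functions $Y$ do not belong to $\Hc$, so we smooth and truncate them. Let $\varphi$ be a standard mollifier supported in $\{|y|_k\le k^{-40}\}$. Let $\widetilde Y$ be $(Y*\varphi)\one_{\{\|Y*\varphi\|_\Hc\le\beta/2\}}$ minus its $\Euv$-expectation. Then $\|\widetilde Y\|_\Hc\le\beta$. Let $\Sigma_{u,v}$ be the covariance operator of $\widetilde Y$ under $\Euv$.

A \emph{cell} is a dyadic square $\cell$ of side $2^{-k}$. Define
\[
E_\cell=\{(u,v):u\in\cell,\ |u-v|_k\le k^\alpha\},\qquad
t_\cell=\frac{N_k(\one_{E_\cell})}{\Pi_k(E_\cell)},\qquad
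\Sigma_\cell=\int_{E_\cell}\Sigma_{u,v}\,d\Pi_k .
\]
The mass $\Pi_k(E_\cell)$ is bounded above and below. Let $S_\cell$ be the sum of $\widetilde Y$ over the pieces of $\Sc_k$ which lie in $E_\cell$. Given $\Sc_k$, the vectors $S_\cell$ are independent and centred. We write their covariances as $t_\cell\Gamma_\cell$. Their Gaussian counterparts are
\begin{equation}\label{eq:Z}
Z_\cell=\int_{E_\cell}\widetilde Y\,d\mathcal W_k ,
\end{equation}
which are independent with laws $\Nc(0,\Sigma_\cell)$.

Given $\Sc_{k+1}$, we sample $X_k$ in three steps, using fresh randomness for each level and each cell.
\begin{enumerate}
\item Apply Lemma \ref{lem:clt} to the law of $S_\cell$ given $\Sc_k$. Sample the Gaussian vector $U_\cell$ from its conditional law given $S_\cell$.
\item Take the coupling of Lemma \ref{lem:gauss} for $\Sigma_\cell$, $b$ and $\Gamma_\cell$. Sample $Z_\cell$ from the conditional law of $V$ given $U=U_\cell/\sqrt{t_\cell}$. If $t_\cell=0$, sample $Z_\cell$ independently from $\Nc(0,\Sigma_\cell)$.
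\item Sample $X_k$ from its conditional law given $(Z_\cell)_\cell$, under the joint law defined by \eqref{eq:X} and \eqref{eq:Z}.
\end{enumerate}

Let $\Fc_k=\sigma(\Sc_k,X_0,\dots,X_{k-1})$. Given $\Fc_k$, the pieces are still refined according to \eqref{eq:refine}, and the $Z_\cell$ are independent with laws $\Nc(0,\Sigma_\cell)$. So $X_k$ has the law \eqref{eq:X} and is independent of $\Fc_k$. Lemma \ref{lem:gff} then provides $h$. This is the coupling of Theorem \ref{th:main}.

Under $\Q_x$ we sample the $X_k$ from the skeletons by the same rule. Then $\Q_x$ has density $m_k(x)$ on $\Fc_k$, and \eqref{eq:dom} remains true when $f$ also depends on the $X_k$.

\section{The skeleton near a thick point}\label{sec:lln}

From now on we fix a compact set $A\subset D\setminus\{x_0\}$ and $\gamma_0\in(0,1]$. All estimates are uniform in $x\in A$ and $\gamma\in[\gamma_0,2]$, and $k$ is large. The total mass of $\Q_x$ is then bounded above and below. We abbreviate $\xi=\xi(x)$ and use the notation $g,\bar g$ of Lemma \ref{lem:piece}.

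We call a pair $(u,v)$ \emph{near} if $|u-x|_k\vee|v-x|_k\le5k^\alpha$, and \emph{far} if $|u-x|_k\vee|v-x|_k>k^\alpha/2$. A pair may be both. The next proposition says that the near pieces are distributed like a multiple of $\Pi_k$.

\begin{proposition}\label{prop:lln}
There are a random variable $\ell$ and an event $\Ec_k$, both determined by $\Sc_k$, with $\Q_x(\Ec_k^c)\le Ck^{-4}$, such that on $\Ec_k$
\begin{equation}\label{eq:E}
ck^2\le\ell\le k^6,\qquad N_k(\xi\bar g^5\one_{\mathrm{far}})\le1,\qquad |u-x|_k\ge k^{-10}\ \text{ for all }u\in\Sc_k .
\end{equation}
Moreover, for every $f\in L^2(\Pi_k)$ supported on near pairs,
\begin{equation}\label{eq:lln}
\Q_x\big[(N_k(f)-\ell\,\Pi_k(f))^2;\,\Ec_k\big]\le Ck^{2+3\alpha}\,\Pi_k(f^2).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathsf R$ be the set of near pairs with $|u-x|_k\wedge|v-x|_k\ge k^{-10}$. Then $\Pi_k(\mathsf R)$ is of order $k^{2\alpha}$. We take $\ell=N_k(\one_{\mathsf R})/\Pi_k(\mathsf R)$ and let $\Ec_k$ be the event \eqref{eq:E}, with $c$ small. In this proof, a mark means a $k$-mark and $\|\cdot\|$ is the norm of $L^2(\Pi_k)$.

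\medskip
\emph{Step 1: first moments.} Call a piece \emph{ordinary} if it joins two marks of the same arc, and \emph{special} if the corresponding part of the path visits $x$. Only the piece starting at $x_0$ can be neither.

Under $\nu^*_{y,z}$, the ordinary pieces have intensity at most $G_*(y,u)G_*(v,z)\,\Pi_k(du,dv)$, with equality for $u,v\in D$. The same holds for the final arc, with $y=x$ and with $G_*(\cdot,z)$ replaced by $1$. Note that $G_*(x,u)\le Ck\,g(u)$.

There are $1+n$ special pieces, where the number $n$ of marked excursions is Poisson with mean $O(k)$. Each joins the last mark of one arc to the first mark of the next marked arc. Given $n$, these two marks are independent. The first and the last mark of a marked excursion each have density
\[
\kappa_kG_*(x,u)G_k(u,x)/\log(R_*(x)/r_k)\le Cg(u)\,\kappa_kG_k(u,x).
\]
The last mark of the initial arc has density $\kappa_kG_*(x_0,u)G_k(u,x)/G_*(x_0,x)$, and the first mark of the final arc has density $\kappa_kG_k(x,v)$. Since
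\begin{equation}\label{eq:xiPi}
\xi\,\Pi_k(du,dv)=\kappa_k^2G_k(u,x)G_k(x,v)\,du\,dv
\end{equation}
and $\xi\le C\bar g$, the law of a special piece given $n$, on $\{u\neq x_0\}$, is at most $C\bar g^3(1+G_*(x_0,u))\Pi_k$.

Altogether, the pieces which do not start at $x_0$ have intensity at most $Ck^2\bar g^3(1+G_*(x_0,u))\Pi_k$. So the last condition in \eqref{eq:E} fails on an event of measure at most $Ck^{-17}$. By \eqref{eq:xiPi} and the exponential decay of $K_0$, these pieces contribute at most $Ce^{-ck^\alpha}$ to $\Q_x[N_k(\xi\bar g^5\one_{\mathrm{far}})]$.

The piece $(x_0,v)$ is special with probability $O(G_k(x_0,x))$. Otherwise $v$ has density at most $C\kappa_kG_k(x_0,v)G_*(v,x)$. Its contribution is therefore $O(kG_k(x_0,x))$. By Markov's inequality, the second condition in \eqref{eq:E} fails on an event of measure at most $Ck^{-4}$.

\medskip
\emph{Step 2: second moments.} Let $f$ be supported on $\mathsf R$, and let $N^o(f)$ be its sum over the ordinary pieces of one arc. By the Markov property,
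\begin{align*}
\nu^*_{y,z}[N^o(f)]&=\Pi_k\big(f\,G_*(y,u)G_*(v,z)\big),\\
\nu^*_{y,z}[N^o(f)^2]&=\Pi_k\big(f^2G_*(y,u)G_*(v,z)\big)+2J\big(f\,G_*(y,u),\,f\,G_*(v,z)\big),
\end{align*}
where
\[
J(f_1,f_2)=\iint f_1(u,v)\big[\kappa_k^{-1}\delta(v-u')+G_*(v,u')\big]f_2(u',v')\,\Pi_k(du,dv)\,\Pi_k(du',dv').
\]
The Dirac term accounts for consecutive pieces. It is at most $\|f_1\|\|f_2\|$ by the Cauchy--Schwarz inequality. For pairs in $\mathsf R$ we have
\[
G_*(x,u)=k\log2+O(\log k),\qquad G_*(v,u')=k\log2+O\big(\log k+\log_+(1/|v-u'|_k)\big),
\]
and the first estimate also holds for $G_*(v,x)$. Schur's test then gives, for $f_1,f_2$ supported on $\mathsf R$,
\begin{equation}\label{eq:J}
\big|J(f_1,f_2)-k\log2\;\Pi_k(f_1)\Pi_k(f_2)\big|\le Ck^{2\alpha}(\log k)\|f_1\|\|f_2\| .
\end{equation}

Assume now that $\Pi_k(f)=0$. The leading terms cancel, so $\Pi_k(fG_*(x,u))$ and $\Pi_k(fG_*(v,x))$ are $O(k^\alpha\log k)\|f\|$. Consequently
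\[
\big|\nu^*_{x,x}[N^o(f)]\big|\le Ck^{1+\alpha}(\log k)\|f\|,\qquad
\nu^*_{x,x}[N^o(f)^2]\le Ck^{2+2\alpha}(\log k)\|f\|^2 .
\]
Up to the factor $a$, these bound the mean and the variance of the sum over all excursions. For the initial and the final arc, one of the two outer Green functions is bounded, and the same formulas give a second moment $O(k^2)\|f\|^2$. For the special pieces, Step 1 and the Cauchy--Schwarz inequality give a second moment at most $C\,\Q_x[(1+n)^2](\log k)^3\|f\|^2$. We have shown that
\begin{equation}\label{eq:centred}
\Q_x[N_k(f)^2]\le Ck^{2+3\alpha}\|f\|^2\qquad\text{if $f$ is supported on $\mathsf R$ and }\Pi_k(f)=0 .
\end{equation}

\medskip
\emph{Step 3: conclusion.} Let $Z\le N_k(\one_{\mathsf R})$ be the sum of $N^o(\one_{\mathsf R})$ over the excursions. By the formulas of Step 2, its mean is of order $k^2\Pi_k(\mathsf R)$ and its variance is at most $Ck^3\Pi_k(\mathsf R)^2$. A Poisson sum of nonnegative terms falls below half of its mean with probability at most $\exp(-(\E Z)^2/(8\operatorname{Var}Z))$. Hence $\Q_x(\ell<ck^2)\le Ce^{-ck}$. The other pieces contribute less in expectation, so $\Q_x[\ell]\le Ck^2$ and $\Q_x(\ell>k^6)\le Ck^{-4}$. This proves the bound on $\Q_x(\Ec_k^c)$.

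For $f$ supported on $\mathsf R$, apply \eqref{eq:centred} to $f-\Pi_k(f)\one_{\mathsf R}/\Pi_k(\mathsf R)$ to obtain \eqref{eq:lln}. The remaining near pairs have $\Pi_k$-measure $O(k^{-20})$, and none of them is a piece on $\Ec_k$. They therefore change $N_k(f)-\ell\Pi_k(f)$ by at most $Ck^{6}k^{-10}\|f\|$.
\end{proof}

\section{Comparison of the two martingales}\label{sec:hellinger}

Define
\[
W_k=\frac{m_{k+1}(x)}{m_k(x)},\qquad W'_k=\frac{m'_{k+1}(x)}{m'_k(x)}=e^{\gamma X_k(x)-a\log2},\qquad
H_k=\E\Big[\big(\sqrt{W_k}-\sqrt{W'_k}\big)^2\,\Big|\,\Fc_k\Big].
\]
Under $\P$, both $W_k$ and $W_k'$ are positive with conditional mean one, so $H_k\le2$. The main estimate of the paper is the following.

\begin{proposition}\label{prop:hellinger}
We have $\Q_x[H_k]\le Ck^{-1.99}$, uniformly in $x\in A$ and $\gamma\in[\gamma_0,2]$.
\end{proposition}

\begin{proof}
Write $\E_k=\E[\,\cdot\mid\Fc_k]$, $L=L_k(x)$ and $\Delta=L_{k+1}(x)-L_k(x)$. Call a cell \emph{central} if its $|\cdot|_k$-distance to $x$ is at most $2k^\alpha$. There are $O(k^{2\alpha})$ central cells. The pairs which lie in $E_\cell$ for some central cell are near, and all other pairs are far.

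\medskip
\emph{Step 1: a good event.} We have $\Pi_k(\xi^2\bar g^{10})\le C$ and $\Pi_k(\xi\bar g^5\one_{\mathrm{far}})\le Ck^{-10}$, by Lemma \ref{lem:piece}(i) and \eqref{eq:xiPi}. So Proposition \ref{prop:lln} gives
\begin{equation}\label{eq:lln2}
\Q_x\big[(N_k(f)-\ell\,\Pi_k(f))^2;\,\Ec_k\big]\le Ck^{2+3\alpha}\qquad\text{whenever }|f|\le C\xi\bar g^5 .
\end{equation}
Apply this to $f=\xi$, and apply \eqref{eq:lln} to $f=\one_{E_\cell}$. For every central cell we obtain
\begin{equation}\label{eq:levels}
\Q_x\big[(L-\ell)^2+(t_\cell-\ell)^2;\,\Ec_k\big]\le Ck^{2+3\alpha}.
\end{equation}
Let $\Gc_k\subset\Ec_k$ be the event that $L$ and all central $t_\cell$ lie in $[\ell/2,2\ell]$, and that $N_k(\xi\bar g^5)\le2\ell\,\Pi_k(\xi\bar g^5)$. By Chebyshev's inequality,
\begin{equation}\label{eq:G}
\Q_x(\Gc_k^c)\le Ck^{-2+5\alpha}.
\end{equation}
We work on $\Gc_k$ for the rest of the proof. There $L\ge ck^2$ and $N_k(\xi\bar g^5)\le CL$, and every piece has $\bar g\le C\log k$.

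\medskip
\emph{Step 2: linearisation of $\log W_k$.} By Lemma \ref{lem:piece}(ii), $\Euv[e^{sY(x)}]\le\exp(Cs^2\bar g\xi)$ for $|s|\le c/\bar g$. Hence
\begin{equation}\label{eq:subgauss}
\E_k[e^{s\Delta}]\le e^{Cs^2L}\qquad\text{for }|s|\le c/\log k .
\end{equation}
Since $L_k^{(3)}\le CL$, the expansion of Lemma \ref{lem:asymp} applies to $m_k(x)$. Combined with the upper bound on $m_{k+1}(x)$ from that lemma, it gives $W_k\le Ce^{C|\Delta|/\sqrt L}$. Therefore, for each fixed $p$ and all large $k$,
\begin{equation}\label{eq:moments}
\E_k[W_k^p]+\E_k[(W'_k)^p]\le C_p .
\end{equation}

Given $\Fc_k$, the variables $L_{k+1}^{(2)}$ and $L_{k+1}^{(3)}$ are sums of independent terms bounded by $\Xi(x)^2$ and $\Xi(x)^3$. By Lemma \ref{lem:piece}(ii), their conditional means and variances are at most $CL$. So, outside an event of conditional probability $C/L$, we have $|\Delta|\le L/2$ and $L_{k+1}^{(3)}\le CL$. The expansion then also applies to $m_{k+1}(x)$, and
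\[
\Big|\log W_k+a\log2-\frac{\gamma\Delta}{\sqrt{2L}}\Big|
\le C\Big(\frac1{\sqrt L}+\frac{\Delta^2}{L^{3/2}}+\frac{|L_{k+1}^{(2)}-L_k^{(2)}|}{L}\Big).
\]

We have $\E_k[L_{k+1}^{(2)}-L_k^{(2)}]=N_k(f_0)$ for a function $f_0$ with $|f_0|\le C\xi\bar g$. Refinement maps $\Pi_k$ to $\Pi_{k+1}$, so
\[
\Pi_k(f_0)=\Upsilon_{k+1}(x,x)-\Upsilon_k(x,x)=0 .
\]
Also $\E_k[\Delta^4]\le CL^2$ by \eqref{eq:subgauss}. It follows that
\begin{equation}\label{eq:Dk}
\mathcal D_k:=\E_k\big[1\wedge\log^2(W_k/W'_k)\big]
\le\frac C{k^2}+\frac{C\,N_k(f_0)^2}{k^4}+C\,\E_k\Big[\Big(\frac\Delta{\sqrt L}-\sqrt2X_k(x)\Big)^2\Big].
\end{equation}
By \eqref{eq:lln2}, the $\Q_x$-integral of the second term over $\Gc_k$ is at most $Ck^{-2+3\alpha}$. It remains to bound the third term.

\medskip
\emph{Step 3: smoothing and truncation are harmless.} We claim that if $|u-v|_k\le k^\alpha$ and $|u-x|_k\wedge|v-x|_k\ge k^{-10}$, then
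\begin{equation}\label{eq:smooth}
\Euv\big[(Y(x)-\widetilde Y(x))^2\big]\le Ck^{-19}.
\end{equation}

We have $\|Y*\varphi\|_\Hc\le Ck^{80\alpha}\|Y\|_{H^{1-\alpha}}$. By Lemma \ref{lem:piece}(iii), every $L^q$ norm of this variable is $O(k^{83\alpha})$. As $\beta=k^{90\alpha}$, we get $\Euv\|Y*\varphi-\widetilde Y\|_\Hc^2\le Ck^{-19}$.

Next let $|y-x|_k\le k^{-40}$. The inserted points have intensity $\kappa'_k\xi(w)\,dw$. So with probability at least $1-Ck^{-40}\log k$, none of them is within $|\cdot|_k$-distance $k^{-20}$ of $x$. In that case the bound $|K_0'(r)|\le C(1+1/r)K_0(r)$ gives
\[
|Y(y)-Y(x)|\le Ck^{-20}(\Xi(x)+\xi).
\]
On the complementary event we use the Cauchy--Schwarz inequality and $\Euv[Y(y)^4]\le C\log^4k$. Thus $\Euv[(Y(y)-Y(x))^2]\le Ck^{-19}$. Averaging over $y$ proves \eqref{eq:smooth}.

The sets $E_\cell$ of the central cells contain at most $k^7$ pieces in total. The far pieces contribute at most $C$ to the conditional variance of $\Delta$, by \eqref{eq:E}. In the white noise integral \eqref{eq:X}, the far pairs contribute a variance $O(k^{-10})$. So do the pairs with a point within $|\cdot|_k$-distance $k^{-10}$ of $x$, in both \eqref{eq:X} and \eqref{eq:Z}. Summing over central cells, we get
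\begin{equation}\label{eq:reduce}
\E_k\Big[\Big(\Delta-\sum_\cell S_\cell(x)\Big)^2\Big]\le C,\qquad
\E_k\Big[\Big(\sqrt2X_k(x)-\sum_\cell Z_\cell(x)\Big)^2\Big]\le Ck^{-10}.
\end{equation}

\medskip
\emph{Step 4: one cell.} For a central cell, write
\[
\frac{S_\cell}{\sqrt L}-Z_\cell=\frac{S_\cell-U_\cell}{\sqrt L}
+\sqrt{\frac{t_\cell}L}\Big(\frac{U_\cell}{\sqrt{t_\cell}}-Z_\cell\Big)
+\Big(\sqrt{\frac{t_\cell}L}-1\Big)Z_\cell .
\]
We evaluate each term at $x$, take its second moment under $\E_k$, and integrate over $\Gc_k$ with respect to $\Q_x$.

By Lemma \ref{lem:clt}, the first term gives at most $Ck^{-2}\beta^2\log^2k$. The third gives at most $Ck^{-2+3\alpha}\beta^2$, by \eqref{eq:levels} and $\E_k[Z_\cell(x)^2]\le C\beta^2$.

For the second term we check \eqref{eq:hyp}. For $\vartheta\in\Hc$ we have $t_\cell(\Gamma_\cell-\Sigma_\cell)\vartheta=N_k(f)$, where
\[
f(u,v)=\Big(\Sigma_{u,v}\vartheta-\frac{\Sigma_\cell\vartheta}{\Pi_k(E_\cell)}\Big)\one_{E_\cell}(u,v).
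\]
This $\Hc$-valued function has $\Pi_k(f)=0$. Since $\|\Sigma_{u,v}\|\le\beta^2$, it also satisfies $\Pi_k(\|f\|^2)\le\beta^2\langle\vartheta,\Sigma_\cell\vartheta\rangle$. Applying \eqref{eq:lln} to each coordinate gives
\[
\Q_x\big[\|(\Gamma_\cell-\Sigma_\cell)\vartheta\|^2;\,\Gc_k\big]\le Ck^{-2+3\alpha}\beta^2\langle\vartheta,\Sigma_\cell\vartheta\rangle .
\]
For large $k$, this is \eqref{eq:hyp} with our choice of $b$, where $\mathbf m$ is the law of $\Gamma_\cell$ on $\Gc_k$ under the normalised measure $\Q_x$. By Lemma \ref{lem:gauss}, the second term gives at most $Cb\log k$.

\medskip
Summing over the $O(k^{2\alpha})$ central cells and using \eqref{eq:Dk} and \eqref{eq:reduce}, we find $\Q_x[\mathcal D_k;\Gc_k]\le Ck^{-2+190\alpha}$. Finally,
\[
\big(\sqrt{W_k}-\sqrt{W'_k}\big)^2\le(W_k+W'_k)\big(1\wedge\log^2(W_k/W'_k)\big).
\]
By H\"older's inequality and \eqref{eq:moments} with $p=1000$, we have $H_k\le C\mathcal D_k^{0.999}$ on $\Gc_k$. Jensen's inequality and \eqref{eq:G} finish the proof.
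\end{proof}

\section{Absolute continuity}\label{sec:proofs}

Let $\rho_k=\rho_k(x)=m_k(x)/m'_k(x)$.

\begin{lemma}\label{lem:ratio}
For $k\ge1$ and $y\in(0,1]$,
\[
\Q_x\Big(\sup_{j\ge k}|\log(\rho_j/\rho_k)|>y\Big)\le Cy^{-2}k^{-0.99}.
\]
In particular, $\rho_k$ converges $\Q_x$-almost everywhere to a limit in $(0,\infty)$.
\end{lemma}

\begin{proof}
For $j\ge k$ let $V_j=\sqrt{\rho_k/\rho_j}$. Under $\Q_x$, the process $V_j^2$ is a martingale, and the conditional mean of $V_{j+1}$ given $\Fc_j$ is
\[
V_j\,\E\Big[\sqrt{W_jW'_j}\,\Big|\,\Fc_j\Big]=V_j(1-H_j/2).
\]
Let $\sigma$ be the first $j\ge k$ with $|V_j-1|>y/4$. For every $n\ge k$,
\[
\Q_x\big[(V_{n\wedge\sigma}-1)^2\big]=2\,\Q_x[1-V_{n\wedge\sigma}]
=\Q_x\Big[\sum_{k\le j<n\wedge\sigma}V_jH_j\Big]\le2\sum_{j\ge k}\Q_x[H_j].
\]
The event in the lemma implies $\sigma<\infty$, so Proposition \ref{prop:hellinger} concludes.
\end{proof}

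\subsection{The subcritical case}

\begin{proof}[Proof of Theorem \ref{th:main} for $\gamma<2$]
On the product of $\Fc_\infty$ with the Borel sets of $A$, consider the finite measures
\[
\mathbf Q=\Q_x(d\omega)\,dx,\qquad\mathbf Q'=\P(d\omega)\,M_X^\gamma(dx).
\]
The sequence $(X_j)_{j\ge k}$ is independent of $\Fc_k$, so \eqref{eq:mprime} also holds conditionally on $\Fc_k$. Together with Lemma \ref{lem:density}, this shows that $\rho_k$ is the density of $\mathbf Q$ with respect to $\mathbf Q'$ at level $k$.

Let $\rho_\infty=\limsup_k\rho_k$. By Lemma \ref{lem:ratio} it is finite $\mathbf Q$-almost everywhere. The Lebesgue decomposition along a filtration therefore gives $\mathbf Q=\rho_\infty\mathbf Q'$. Both $\mu^\gamma$ and $M_X^\gamma$ are $\Fc_\infty$-measurable, so \eqref{eq:dom} implies that almost surely
\begin{equation}\label{eq:ac}
\mu^\gamma(dx)\le\sqrt{2\pi}\,\gamma\,\rho_\infty(x)\,M_X^\gamma(dx)\qquad\text{on }A .
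\end{equation}
Let $A$ increase to $D\setminus\{x_0\}$. Since $\mu^\gamma(\{x_0\})=0$, Lemma \ref{lem:gff} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fields}]
The first claim was shown in Section \ref{subsec:field}. For the second, by \eqref{eq:dom} it is enough to argue $\mathbf Q$-almost everywhere.

By \eqref{eq:lln2}, \eqref{eq:G} and the Borel--Cantelli lemma, $\Gc_k$ holds for all large $k$ and $L_k^{(2)}/L_k\to\Upsilon_0(x,x)$. Lemmas \ref{lem:asymp} and \ref{lem:ratio} then show that
\[
\gamma\big(\sqrt{2L_k(x)}-X_{<k}(x)\big)+\tfrac14\log L_k(x)
\]
converges. Under $\mathbf Q'$, the variables $X_j(x)$ are i.i.d.\ with mean $\gamma\log2$. Since $\mathbf Q\ll\mathbf Q'$, we get $X_{<k}(x)/k\to\gamma\log2$. Hence $L_k(x)/k^2$ has a positive finite limit, and $\frac14\log L_k(x)$ may be replaced by $\frac12\log k$.
\end{proof}

\subsection{The critical case}

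The expectation of $\mu^\gamma/(2-\gamma)$ diverges as $\gamma\uparrow2$, so we cannot pass to the limit in \eqref{eq:ac} directly. We first restrict to an event on which the Gaussian field is nowhere too large. For $K\ge1$, let $\Bc_K$ be the event that
\[
X_{<k}(y)\le2k\log2+\log(k+1)+K\quad\text{and}\quad|X_k(y)|\le K\sqrt{k+1}\qquad\text{for all }k\ge0,\ y\in A .
\]

\begin{lemma}\label{lem:barrier}
(i) We have $\P(\Bc_K)\to1$ as $K\to\infty$.

(ii) Let $\delta\in(0,1]$, and let $(\sigma_i)$ be a random walk from $0$ with steps $\Nc(-\delta\log2,\log2)$. Then for all $y\ge0$,
\[
\P\big(\sigma_i\le y+\log(i+1)\text{ for all }i\big)\le C\delta(1+y).
\]
\end{lemma}

\begin{proof}
(i) By \eqref{eq:holder}, the increments of $X_{<k}$ have variance at most $C|y-z|_k$. On a cell of side $2^{-k}$, tilt the law by $e^{2X_{<k}}$ evaluated at the centre. The Dudley and Borell inequalities then give $\E[\sup_\cell e^{2X_{<k}}]\le C4^k$. The set $A$ meets $O(4^k)$ cells, so
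\[
\P\big(\sup_AX_{<k}>2k\log2+t\big)\le Ce^{-2t}.
\]
Similarly, $\P(\sup_A|X_k|>t)\le C4^ke^{-ct^2}$. Summing over $k$ proves (i).

(ii) Decompose according to the time $i$ at which the walk attains its overall maximum, and reverse time before $i$. The probability is at most
\[
\P(\sigma_j<0\text{ for all }j\ge1)\ \sum_{i\ge0}q_i\big(y+\log(i+1)\big),\qquad q_i(t)=\P(\sigma_1,\dots,\sigma_i>0,\ \sigma_i\le t).
\]
The first factor is the inverse of the mean of the first descending ladder time. It is at most $C\delta$ by Wald's identity.

By the Cameron--Martin formula, $q_i(t)$ is at most its value for $\delta=0$. For the centred walk, the renewal theorem gives $\sum_iq_i(t)\le C(1+t)$, and the ballot theorem gives $q_i(t)\le C(1+t)^2(i+1)^{-3/2}$. We conclude using $q_i(y+\log(i+1))\le q_i(2y)+q_i(2\log(i+1))$.
\end{proof}

For $k$ a power of $2$, define the $\Fc_{2k}$-measurable event
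\[
\mathcal O_k=\mathcal O_k(x)=\Big\{\max_{k\le j\le2k}\log(\rho_j/\rho_k)>k^{-0.01}\Big\}.
\]
By Lemma \ref{lem:ratio}, $\Q_x(\mathcal O_k)\le Ck^{-0.97}$. If none of $\mathcal O_k,\mathcal O_{2k},\mathcal O_{4k},\dots$ occurs, then $\sup_{j\ge k}\rho_j\le C_2\rho_k$ for an absolute constant $C_2$. Let $A^\gamma_{k_0}$ be the set of $x\in A$ for which $\mathcal O_k(x)$ occurs for some power of two $k\ge k_0$.

\begin{proposition}\label{prop:critical}
For all $\gamma\in[1,2)$ and all large powers of two $k_0$, depending only on $K$ and $A$,
\[
\E\big[\mu^\gamma(A^\gamma_{k_0});\,\Bc_K\big]\le C_K\,(2-\gamma)\,k_0^{-0.07}.
\]
\end{proposition}

\begin{proof}
Let $\delta=2-\gamma$. Under $\Q_x$, only finitely many $\mathcal O_k$ occur. By \eqref{eq:dom}, it is enough to show that
\begin{equation}\label{eq:last}
\Q_x\big(\mathcal O_k\text{ is the last to occur},\ \Bc_K\big)\le C_K\,\delta\,k^{-0.07}.
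\end{equation}
Put $\zeta_j=\gamma\log2-X_j(x)$ and $\Psi=\sum_{j<2k}\zeta_j$. Let $\Bc'\in\Fc_{2k}$ be the event that $|X_j(x)|\le K\sqrt{j+1}$ for all $j<2k$.

\medskip
\emph{Step 1: after level $2k$.} Condition on $\Fc_{2k}$, and consider on $\Fc_n$ the law with density $m'_n/m'_{2k}$ with respect to $\P$. Under this law, the $X_j(x)$ with $2k\le j<n$ are i.i.d.\ $\Nc(\gamma\log2,\log2)$. The conditional law of $\Q_x$ has density $\rho_n/\rho_{2k}$ with respect to it. This density is at most $C_2$ on the event in \eqref{eq:last}.

On $\Bc_K$, the walk $\sigma_i=\sum_{j=2k}^{2k+i-1}(X_j(x)-2\log2)$ stays below $y+\log(i+1)$, where
\[
y=K+\log(2k+1)+2k\delta\log2+\Psi_+ .
\]
Apply Lemma \ref{lem:barrier}(ii), let $n\to\infty$, and use $1\wedge\delta^2k\le\delta\sqrt k$. The left side of \eqref{eq:last} is then at most
\begin{equation}\label{eq:afterk}
C_K\,\delta\;\Q_x\big[\sqrt k+\Psi_+;\,\mathcal O_k\cap\Bc'\big]
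\le C_K\,\delta\Big(k^{0.9}\,k^{-0.97}+\Q_x\big[(\Psi-k^{0.9})_+;\,\Bc'\big]\Big).
\end{equation}

\medskip
\emph{Step 2: before level $2k$.} We show that the last integral is $O(k^{-1/5})$. On $\Bc'$, the indices $j<\sqrt k$ contribute at most $C_Kk^{3/4}$ to $\Psi$. For $\sqrt k\le j<2k$, let $\hat\zeta_j$ be $\zeta_j$ truncated to $[-\log k,\log k]$.

Under the conditional law with density $W'_j$, the variable $\zeta_j$ is $\Nc(0,\log2)$. Since $W_j\le2W'_j+2(\sqrt{W_j}-\sqrt{W'_j})^2$, Proposition \ref{prop:hellinger} gives $\Q_x(\zeta_j\ne\hat\zeta_j)\le Cj^{-1.99}$. Thus
\[
\Q_x\Big[\sum_j|\zeta_j-\hat\zeta_j|;\,\Bc'\Big]\le C_K\sum_{j\ge\sqrt k}j^{-1.49}\le C_Kk^{-1/5}.
\]

By symmetry $\E[W'_j\hat\zeta_j\mid\Fc_j]=0$. So the conditional mean of $\hat\zeta_j$ under $\Q_x$ is at most
\[
(\log k)\,\E\big[|W_j-W'_j|\,\big|\,\Fc_j\big]\le2(\log k)\sqrt{H_j}\le(\log k)\big(k^{-1/5}+k^{1/5}H_j\big).
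\]
The sum of these means is at most $2k^{4/5}\log k$, plus a term whose integral is $O(k^{0.2-0.495}\log k)$.

What is left of $\Psi$ is a martingale with at most $2k$ increments, each bounded by $2\log k$. By Azuma's inequality, its excess over $k^{4/5}$ has integral $O(k^{-1})$. The deterministic terms $C_Kk^{3/4}$, $2k^{4/5}\log k$ and $k^{4/5}$ add up to less than $k^{0.9}$. This proves the claim, and \eqref{eq:afterk} gives \eqref{eq:last}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for $\gamma=2$]
Choose a sequence $\gamma\uparrow2$ along which both limits in \eqref{eq:defcrit} hold almost surely. Along this sequence, let
\[
\eta_{k_0}=\liminf\frac{\mu^\gamma(A^\gamma_{k_0})}{2-\gamma}.
\]
By Fatou's lemma and Proposition \ref{prop:critical}, $\E[\eta_{k_0};\Bc_K]\le C_Kk_0^{-0.07}$.

Let $O$ be the interior of $A$ with the finitely many points of $\Sc_{k_0}$ removed. Outside $A^\gamma_{k_0}$ we have $\rho_\infty\le C_2\rho_{k_0}$. So by \eqref{eq:ac} and Lemma \ref{lem:gff}, $\mu^\gamma\le\bar\rho\,M^\gamma$ on $O\setminus A_{k_0}^\gamma$, where
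\[
\bar\rho=C\sup_{\gamma\in[1,2]}\rho_{k_0}e^{-\gamma F}
\]
is continuous on $O$. Divide by $2-\gamma$ and pass to the limit. For every continuous $\phi:O\to[0,1]$ with compact support, we obtain
\[
\int\phi\,d\mu^2\le\int\phi\,\bar\rho\,dM^2+\eta_{k_0}.
\]

Letting $\phi$ decrease to the indicator of a compact $M^2$-null set, we see that the singular part of $\mu^2$ with respect to $M^2$ gives mass at most $\eta_{k_0}$ to $O$. Since $\mu^2$ has no atoms, the same bound holds on the interior of $A$. Let $k_0\to\infty$, then $K\to\infty$, and finally let $A$ increase to $D\setminus\{x_0\}$. The singular part vanishes almost surely.
\end{proof}

\appendix

\section{Proofs of the Gaussian coupling lemmas}\label{app:gauss}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Let $P_0$ be the spectral projection of $\Sigma$ on $[0,b]$, and for $i\geq1$ let $P_i$ be its spectral projection on $(4^{i-1}b,4^ib]$. These vanish for $i>I$, where $I\le C\log(2+\|\Sigma\|/b)$. For $\theta\in\Hc$ put
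\[
\theta_i=\big(P_0+\dots+P_{i-1}+\tfrac12P_i\big)\theta,\qquad\text{so that}\qquad\langle\theta_i,\Sigma\theta_i\rangle\le4^ib\|\theta\|^2 .
\]
Define the block-triangular operator $\mathsf T$ by $\mathsf T^*\theta=\sum_iP_i(\Gamma-\Sigma)\theta_i$. Then $\mathsf T+\mathsf T^*=\Gamma-\Sigma$. Let $\Sigma_b=\Sigma+b\,\mathrm{Id}$ and $\mathsf A=\mathsf T\Sigma_b^{-1/2}$. Expanding the product gives
\begin{equation}\label{eq:square}
(\Sigma_b^{1/2}+\mathsf A)(\Sigma_b^{1/2}+\mathsf A)^*=\Gamma+b\,\mathrm{Id}+\mathsf A\mathsf A^* .
\end{equation}

View Gaussian vectors as processes indexed by $\Hc$, and let $g_1,\dots,g_4$ denote processes with covariance $\mathrm{Id}$. By \eqref{eq:square},
\[
U+\sqrt b\,g_1+\mathsf Ag_2\overset{\mathrm{law}}=(\Sigma_b^{1/2}+\mathsf A)g_3,
\qquad
V+\sqrt b\,g_4\overset{\mathrm{law}}=\Sigma_b^{1/2}g_3,
\]
when the terms on each left side are independent. Glue these Gaussian families along their common marginals, conditionally independently. We obtain a jointly Gaussian family in which both identities hold almost surely. Then
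\[
U-V=\mathsf A(g_3-g_2)+\sqrt b\,(g_4-g_1).
\]
Since $\Sigma_b\ge4^{i-1}b$ on the range of $P_i$,
\begin{equation}\label{eq:pointwise}
\E_\Gamma\big[\langle U-V,\theta\rangle^2\big]\le8b\|\theta\|^2+8\|\mathsf A^*\theta\|^2
\le8b\|\theta\|^2+32\sum_{i=0}^I\frac{\|(\Gamma-\Sigma)\theta_i\|^2}{4^ib}.
\end{equation}
The vectors $\theta_i$ do not depend on $\Gamma$. By \eqref{eq:hyp}, each term of the sum has $\mathbf m$-integral at most $b\|\theta\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clt}]
Replace each summand by its conditional expectation on a finite partition, chosen so fine that the squared $L^2$ errors add up to at most $\beta^2$. The lost covariance can be restored at the end by adding an independent Gaussian vector to $U$. So we may assume that each summand takes finitely many values and that $\Hc$ is finite-dimensional.

Reveal the $j$-th summand through a sequence of yes-or-no questions. Its conditional expectations form a martingale whose steps take two values. Realise each step by a standard Brownian motion on the segment joining these two values. This gives independent continuous martingales $\mathsf M_j$ in the ball of radius $\beta$, which equal the summands from some times $\tau_j$ on. The covariance rate of $\mathsf M_j$ is $v_j(s)v_j(s)^*$, where $\|v_j(s)\|=\one_{\{s<\tau_j\}}$.

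The process $\|\mathsf M_j(s)\|^2-s\wedge\tau_j$ is a martingale. So at any time $s$, the conditional expectation of $(\tau_j-s)_+$ is at most $\beta^2$. Hence $\P(\tau_j>2r\beta^2)\le2^{-r}$ for all integers $r\ge0$. Taking $s_0=C\beta^2\log(2n)$, we get
\begin{equation}\label{eq:tail}
\sum_j\E[(\tau_j-s_0)_+]\le\beta^2 .
\end{equation}

The martingale $\mathsf M=\sum_j\mathsf M_j$ has covariance rate $\Gamma_s=\sum_jv_j(s)v_j(s)^*$. Let $\Sigma_s=\E[\Gamma_s]$, so that $\|\Sigma_s\|\le n$. By independence,
\[
\E\|(\Gamma_s-\Sigma_s)\vartheta\|^2\le\sum_j\E\langle v_j(s),\vartheta\rangle^2=\langle\vartheta,\Sigma_s\vartheta\rangle .
\]
This is \eqref{eq:hyp} with $b=1$. The coupling of Lemma \ref{lem:gauss} for $\Sigma_s$ and $\Gamma_s$ is jointly Gaussian. Its second component is therefore $\mathsf K_s$ times the first, plus $\mathsf K'_s$ times an independent standard Gaussian vector, for some matrices $\mathsf K_s,\mathsf K'_s$. With $\mathsf B$ an independent standard Brownian motion in $\Hc$, set
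\[
U=\int_0^\infty\big(\mathsf K_s\,d\mathsf M_s+\mathsf K'_s\,d\mathsf B_s\big).
\]
This continuous martingale has the deterministic covariance rate $\Sigma_s$. So $U$ is Gaussian, with covariance $\int_0^\infty\Sigma_s\,ds=\operatorname{Cov}(S)$.

We bound $\E\langle S-U,\theta\rangle^2$ by the It\^o isometry. By Lemma \ref{lem:gauss}, the times $s\le s_0$ contribute at most $Cs_0\log(2+n)\|\theta\|^2$. By \eqref{eq:tail}, the later times contribute at most $4\beta^2\|\theta\|^2$.
\end{proof}

\begin{remark}
Both couplings can be chosen to depend measurably on their data. Indeed, the jointly Gaussian couplings satisfying \eqref{eq:pointwise} form a nonempty compact set of laws defined by Borel conditions. So do the couplings satisfying the conclusion of Lemma \ref{lem:clt}. The measurable selection theorem therefore applies.
\end{remark}

\section{Proof of Lemma \ref{lem:piece}}\label{app:piece}

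By scaling we take $k=0$. Write $G=G_0$, $G'=G_1$ and $\kappa'=\kappa'_0$.

\begin{proof}[Proof of (i)]
The function $K_0(r)$ is comparable to $e^{-r}\psi(r)$, where $\psi(r)=\log(2+1/r)/\sqrt{1+r}$. The function $\psi$ is decreasing and satisfies $\psi(r/2)\le C\psi(r)$. One of $|u-x|$ and $|v-x|$ is at least $|u-v|/2$. Hence
\[
\psi(|u-x|)\,\psi(|v-x|)\le C\bar g\,\psi(|u-v|),
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $s=c/\bar g$ with $c$ small. For a sub-piece $(w,w')$ write $\xi'=\xi_1(w,w';x)$. By (i),
\[
e^{s\xi'}-1\le s\,\xi'\,e^{Cs(g(w)+g(w'))}.
\]
If $c$ is small enough, the factor $e^{Csg(w)}$ is at most $2$ for $w\in\{u,v\}$, and at most $e^{g(w)/2}$ for an inserted point.

Expand $e^{s\Xi(x)}=\prod(1+(e^{s\xi'}-1))$ as a sum over subsets of the sub-pieces. Fix the size $n\ge1$ of the subset, integrate against \eqref{eq:refine}, and sum over the unselected sub-pieces using \eqref{eq:resolvent}. The result is at most $s^n/G(u,v)$ times a product of $n+1$ factors, one for each link of the chain $u,x,\dots,x,v$.

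The first factor is at most
\[
2G'(u,x)+\kappa'\int G(u,w)e^{g(w)/2}G'(w,x)\,dw\le CG(u,x).
\]
This bound holds because the singularities are integrable and $G'$ decays at twice the rate of $G$. In the same way the last factor is at most $CG(x,v)$. Each of the other factors is at most
\[
\kappa'\int G'(x,w)^2e^{g(w)}dw+\kappa'^2\iint G'(x,w)e^{g(w)/2}G(w,w')e^{g(w')/2}G'(w',x)\,dw\,dw'\le C .
\]
Summing over $n$ gives $\Euv[e^{s\Xi(x)}]\le1+Cs\,\xi(x)$. Therefore $\Euv[\Xi(x)^n]\le C\,n!\,s^{1-n}\xi(x)$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $r=|u-v|$. We have
\[
|\nabla\xi(y)|\le C\xi(y)\big(1+|y-u|^{-1}+|y-v|^{-1}\big).
\]
By (i), $\xi(y)$ has at most logarithmic singularities at $u$ and $v$, is bounded elsewhere, and decays exponentially in $|y-u|-r$. Hence $\|\xi\|_{W^{1,p}}\le C_p(1+r)^2$ for $1<p<2$. The embedding $W^{1,p}(\R^2)\subset H^{2-2/p}(\R^2)$ gives the first bound.

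The refinement of $(u,v)$ can be obtained by sampling a Brownian bridge from $u$ to $v$ at the times of a Poisson process of rate $\lambda_1-\lambda_0$. The duration of the bridge has density $\pi e^{-t/2}p_t(u,v)/G(u,v)$. It exceeds $t\ge1$ with probability at most $Ce^{2r-t/2}$. So the number of sub-pieces and the diameter of the bridge both have $L^q$ norm at most $C_q(1+r)$, for every $q$. Applying the first bound to each sub-piece gives the second.
\end{proof}

\end{document}
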